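\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hyp}{Assumption}
\theoremstyle{definition}
\newtheorem{ex}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Entropic convergence out of equilibrium]{Entropic convergence and hypercontractivity for anharmonic Langevin systems out of equilibrium.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a Hamiltonian system in which some of the velocities are coupled to Langevin baths at different temperatures. Its steady state is not explicit. We prove that the semigroup is hypercontractive with respect to this steady state, so that relative entropy and variance decay exponentially fast. The assumptions are a bracket condition and an observability property at high energy. They involve neither a bounded Hessian nor the temperatures, and they hold for Fermi--Pasta--Ulam--Tsingou chains of any length. For polynomial chains of at least three oscillators the answer is complete: entropy decays exponentially if and only if the degree of the coupling is at least that of the pinning. When the forces are Lipschitz, we also obtain a logarithmic Sobolev inequality for the steady state, with no smallness condition.
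\end{abstract}

\maketitle

\textit{Key words:} Langevin diffusion, entropic convergence, hypocoercivity, hypercontractivity, non-equilibrium steady state, chains of oscillators, Lyapunov conditions.

\section{Settings and main results.}

Let $H:\R^n\to[1,\infty)$ be a smooth energy and $X$ a smooth vector field with
\[
XH=0,\qquad \operatorname{div}X=0 .
\]
Let $B\subset\{1,\dots,n\}$ be a non-empty set of coordinates such that $\partial_bH=z_b$ for $b\in B$. We write $z_B=(z_b)_{b\in B}$ and regard $\R^B$ as a subspace of $\R^n$, with basis $(e_b)$. The main example is
\begin{equation}\label{eqHam}
z=(x,y),\qquad H=U(x)+\tfrac12|y|^2,\qquad X=y\cdot\na_x-\na U\cdot\na_y ,
\end{equation}
where $z_B$ is a subset of the velocities. Each $z_b$ is coupled to a bath with friction $\gamma_b>0$ and temperature $T_b>0$, and may be subject to a non-conservative force $F_b$. With $D_b=\gamma_bT_b$ and independent Brownian motions $W^b$, the dynamics is
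\begin{equation}\label{eqSDE}
\mathrm dZ_t=X(Z_t)\dd t+\sum_{b\in B}\Big[\big(F_b(Z_t)-\gamma_bZ_{t,b}\big)\dd t+\sqrt{2D_b}\dd W^b_t\Big]e_b ,
\end{equation}
and its generator is
\[
L=X+\sum_{b\in B}\big[(F_b-\gamma_bz_b)\partial_b+D_b\partial_b^2\big].
\]
We write $P_tf(z)=\E_zf(Z_t)=\int\rho_t(z,z')f(z')\dd z'$. If $\mu$ is an invariant probability measure, $P_t^*$ is the adjoint of $P_t$ in $\mathbb L^2(\mu)$, so that an initial law $f\mu$ becomes $(P_t^*f)\mu$ at time $t$. We denote by $\|\cdot\|_p$ the norm of $\mathbb L^p(\mu)$, and set
\[
\Var_\mu(g)=\int g^2\dd\mu-\Big(\int g\dd\mu\Big)^2,\qquad
\Ent_\mu(f)=\int f\ln\frac{f}{\int f\dd\mu}\dd\mu .
\]
The question is whether there exist $C,\lambda>0$ such that, for all probability densities $f$ and all $t\ge0$,
\begin{equation}\label{eqEnt}
\Ent_\mu(P_t^*f)\le Ce^{-\lambda t}\Ent_\mu(f).
\end{equation}

\medskip

Most of what is known concerns \eqref{eqHam} with a bath on every velocity, one temperature and $F=0$. Then $\mu$ is the Gibbs measure. Villani \cite{Villani} proved entropic convergence when $\mu$ satisfies a log-Sobolev inequality and $\na^2U$ is bounded. Cattiaux, Guillin, Monmarch\'e and Zhang \cite{CGMZ} reached potentials such as $|x|^4$, by means of multipliers and a weighted log-Sobolev inequality. Lu \cite{Lu} and Li and Lu \cite{LL1,LL2} recently obtained rates of optimal order and hypercontractivity for convex potentials, and entropy decay for a class of semiconvex ones. All these proofs start from a functional inequality for an explicit measure.

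Unbounded Hessians are one of the open problems discussed in \cite[Section 9]{Villani}. Another is the chain of oscillators whose two ends are held at different temperatures, the basic model of heat conduction. There the noise acts on two coordinates only and there is no formula for $\mu$. Existence of $\mu$, and convergence in norms weighted by exponentials of $H$, have been established in increasing generality in \cite{EPR,EH,RBT,Carmona,CEHR}. These norms are not comparable to that of $\mathbb L^2(\mu)$, and such results give neither \eqref{eqEnt} nor its analogue for the variance.

Menegaki \cite{Menegaki} proved entropic convergence and a log-Sobolev inequality for small perturbations, with bounded Hessian, of the harmonic chain. Hypercontractivity and log-Sobolev inequalities for non-explicit steady states of kinetic equations are obtained in \cite{Wang,MW,HKMR}, for Lipschitz forces with a contraction property at least at large distances. To our knowledge \eqref{eqEnt} was not known for a chain with quartic coupling and baths at its ends, even at equal temperatures.

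\medskip

We treat the three difficulties together: unbounded Hessian, very degenerate noise and unknown steady state. Let $\mathcal P$ be the algebra of smooth functions $f$ such that, for every multi-index $\alpha$, $|\partial^\alpha f|\le CH^m$ for some $C$ and $m$ depending on $\alpha$. The first assumption is H\"ormander's condition with polynomial bounds.

\begin{hyp}\label{Hyp1}
The coordinate functions, $H$, and the components of $X$ and $F$ belong to $\mathcal P$, and $|F|^2+|\sum_b\partial_bF_b|=o(H)$ at infinity. Each $\partial_i$, $1\le i\le n$, is a finite linear combination, with coefficients in $\mathcal P$, of vector fields
\begin{equation}\label{eqBrackets}
[Y_1,[Y_2,\dots[Y_j,\partial_b]\dots]],\qquad j\ge0,\quad b\in B,\quad Y_1,\dots,Y_j\in\{X\}\cup\{\partial_{b'}:b'\in B\}.
\end{equation}
\end{hyp}

The second one is deterministic. It says that a large energy cannot remain hidden from the baths.

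\begin{hyp}\label{Hyp2}
There exist $c_0,E_0>0$ with the following property. If $E\ge E_0$ and if $z:[0,1]\to\R^n$ and $w:[0,1]\to\R^B$ are continuous paths with
\begin{equation}\label{eqPath}
z(t)=z(0)+\int_0^tX(z(s))\dd s+w(t),\qquad E\le H(z(t))\le4E,
\end{equation}
then $\int_0^1|z_B(t)|^2\dd t+\sup_t|w(t)|^2\ge c_0E$.
\end{hyp}

Let $T_{\min}$ and $T_{\max}$ be the smallest and the largest of the temperatures.

\begin{thm}\label{ThmMain}
Under Assumptions \ref{Hyp1} and \ref{Hyp2}, for all positive frictions and temperatures, \eqref{eqSDE} has a unique invariant probability measure $\mu$. Its density $\rho$ is smooth and positive, and
\begin{equation}\label{eqTails}
\frac1{T_{\max}}\le\liminf_{|z|\to\infty}\frac{-\ln\rho(z)}{H(z)}\le\limsup_{|z|\to\infty}\frac{-\ln\rho(z)}{H(z)}\le\frac1{T_{\min}} .
\end{equation}
Moreover there exist $\lambda,C>0$ such that the following hold, where $Q_t$ is either $P_t$ or $P_t^*$.
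\begin{enumerate}
\item If $1<p\le q<\infty$ and $q-1\le\frac23e^{\lambda t}(p-1)$, then $\|Q_tf\|_q\le\|f\|_p$ for all $f\in\mathbb L^p(\mu)$.
\item For all $t\ge0$, all probability densities $f$ and all $g\in\mathbb L^2(\mu)$,
\[
\Ent_\mu(Q_tf)\le\tfrac32e^{-\lambda t}\Ent_\mu(f),\qquad \Var_\mu(Q_tg)\le\tfrac32e^{-\lambda t}\Var_\mu(g).
\]
\item For all $t\ge1$ and all $z,z'\in\R^n$,
\[
\rho_t(z,z')\le\rho(z')\exp\Big(Ce^{-\lambda t/2}\big(H(z)+H(z')\big)\Big).
\]
\end{enumerate}
\end{thm}

No functional inequality is assumed. When the forces are Lipschitz, we obtain one as a consequence.

\begin{cor}\label{CorLSI}
If in addition $X$ and $F$ are globally Lipschitz, then there is a constant $C$ such that $\Ent_\mu(g^2)\le C\int|\na g|^2\dd\mu$ for all smooth bounded $g$.
\end{cor}

We now describe the networks of oscillators to which Theorem \ref{ThmMain} applies. Take a finite connected graph with vertex set $\mathcal V$. Each vertex $i$ carries a position $x_i\in\R$ and a velocity $y_i\in\R$. Orient the edges arbitrarily and write $x_e=x_i-x_j$ for $e=(i,j)$. In \eqref{eqHam} take, up to an additive constant,
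\[
U(x)=\sum_iU_i(x_i)+\sum_eV_e(x_e).
\]
The baths act on $y_b$, $b\in B\subset\mathcal V$. As in \cite{CEHR}, we say that $B$ \emph{controls} the graph if, starting with $B$ marked, the following rule eventually marks all vertices: when a marked vertex has exactly one unmarked neighbour, that neighbour is marked. An end controls a chain, and a face controls a box of $\mathbb Z^d$.

\begin{thm}\label{ThmNet}
Suppose that $B$ controls the graph, and that the $U_i$ and $V_e$ are smooth, with derivatives of polynomial growth. Suppose that for some $2\le k\le l$ and $c,C>0$:
\begin{enumerate}
\item $|U_i''(r)|\le C(1+|r|)^{k-2}$ and $rU_i'(r)\ge a_i|r|^k-C$, where the $a_i\ge0$ are not all zero;
\item $c|r|^{l-2}\le V_e''(r)\le C|r|^{l-2}$ for large $|r|$, and the zeros of $V_e''$ have finite order.
\end{enumerate}
Then Assumptions \ref{Hyp1} and \ref{Hyp2} hold, for any $F$ with the growth required in Assumption \ref{Hyp1}.
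\end{thm}

The condition $k\le l$ cannot be removed. For $k>l$ even the existence of a steady state is, as far as we know, open in general, but the next statement does not depend on it.

\begin{thm}\label{ThmNo}
Suppose that $B\ne\mathcal V$ controls the graph and that $F=0$. Let the $U_i$ and $V_e$ be polynomials with positive leading coefficients, of even degrees $k$ and $l$ respectively, with $2\le l<k$. Then, whatever the frictions and temperatures, no invariant probability measure satisfies \eqref{eqEnt}.
\end{thm}

Theorems \ref{ThmMain}, \ref{ThmNet} and \ref{ThmNo} immediately give the following.

\begin{cor}\label{CorChain}
Consider a chain of $N\ge3$ oscillators with $F=0$ and baths at both ends, at arbitrary positive temperatures. Let the pinning and the coupling be polynomials with positive leading coefficients, of even degrees $k\ge2$ and $l\ge2$. There is an invariant probability measure satisfying \eqref{eqEnt} if and only if $l\ge k$.
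\end{cor}

Finally we return to the Langevin diffusion with a bath on every velocity. The next statement extends the convergence result of \cite[Corollary 3]{CGMZ} to several temperatures and non-gradient forces. In exchange it requires bounds on the higher derivatives, and its rate is not explicit.

\begin{cor}\label{CorLang}
In \eqref{eqHam}, let $z_B=y$. Suppose that $U\ge1$, that each derivative of $U$ is bounded by a constant times a power of $U$, and that outside a compact set
\[
|\na^2U|\le CU^{2\eta},\qquad|\na U|^2\ge cU^{2\eta+1}
\]
for some $\eta\ge0$. Then Theorem \ref{ThmMain} applies, for any $F$ with the growth required in Assumption \ref{Hyp1}.
\end{cor}

The usual route to hypercontractivity for a non-reversible diffusion goes through a Harnack inequality \cite{Wang}, and so through a comparison of trajectories with different starting points. Such a comparison is hard to obtain for an anharmonic system at high energy. We avoid it by two observations. First, a Lyapunov condition already implies an $\mathbb L^2$--$\mathbb L^4$ bound, provided that $\rho_1(z,z')\le e^{aH(z')}\rho(z')$ for \emph{some} constant $a$, however large. Second, the lower bound on $\rho$ which this requires is itself a consequence of energy dissipation, for a time-reversed system with other frictions and temperatures.

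Section \ref{SecMain} contains the proofs of Theorem \ref{ThmMain} and Corollary \ref{CorLSI}. In Section \ref{SecNet} we prove Theorem \ref{ThmNet} and Corollary \ref{CorLang}, and give examples. Theorem \ref{ThmNo} is proved in Section \ref{SecNo}, and Section \ref{SecRem} collects some remarks.

\section{Proof of Theorem \ref{ThmMain}.}\label{SecMain}

The positive constants $c,C$ may change from line to line. Note that $|z_B|^2\le2H$, so that $z_B\cdot F=o(H)$.

Let $\mathcal M$ be the $\mathcal P$-module spanned by the fields \eqref{eqBrackets}. It is the smallest $\mathcal P$-module which contains the $\partial_b$ and is stable under brackets with $X$ and with the $\partial_b$. By the Jacobi identity it is a Lie algebra. Since
\[
[f\partial_b,Y]=f[\partial_b,Y]-(Yf)\partial_b,
\]
it does not change when $X$ is replaced by $\pm X+\sum_bf_b\partial_b$ with $f_b\in\mathcal P$. In particular $L$ satisfies the parabolic H\"ormander condition.

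The sublevel sets of $H$ are compact and $LH\le CH$, so the process does not explode. Its transition density is smooth in $(t,z,z')$ for $t>0$ \cite{IK}, and so $P_t$ is strong Feller. By hypoellipticity every invariant probability measure has a smooth density. These facts use only Assumption \ref{Hyp1}.

Neither assumption involves $\gamma_b$ or $T_b$. Both are preserved when $(X,F)$ is replaced by $(-X,-F)$. For Assumption \ref{Hyp2} it suffices to reverse time, which changes $w(t)$ into $w(1-t)-w(1)$ and $c_0$ into $c_0/4$.

\subsection{A criterion.}

The next lemma uses only the Markov property. It is a counterpart, on path space, of the splitting into low and high energies by which Lyapunov conditions yield log-Sobolev inequalities in the reversible case \cite{CGWW,CGMZ}.

\begin{lem}\label{LemCrit}
Let $\mu$ be an invariant probability measure with a continuous positive density $\rho$, and let $K_t(z,z')=\rho_t(z,z')/\rho(z')$. Suppose that for some $A,a>0$ and $0<\delta<\theta$,
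\begin{equation}\label{eqCrit}
P_1e^{\theta H}\le Ae^{(\theta-\delta)H},\qquad K_1(z,z')\le e^{aH(z')} .
\end{equation}
Then for every integer $j\ge1$,
\[
K_{j+1}(z,z')\le(j+A^j)\exp\Big(\frac a{j\delta}\big(\theta H(z)+aH(z')\big)\Big).
\]
\end{lem}

\begin{proof}
By the Markov property $K_t(z,z')\le e^{aH(z')}$ for all $t\ge1$. Fix $z$ and $R>0$. For $1\le i\le j$, the measure $\PP_z(Z_i\in\cdot\,,\,H(Z_i)\le R)$ is thus dominated by $e^{aR}\mu$. Since $\mu$ is invariant,
\[
\PP_z\big(Z_{j+1}\in\cdot\,,\ H(Z_i)\le R\big)\le e^{aR}\mu .
\]
It remains to consider the event $\Omega$ on which $H(Z_i)>R$ for all $1\le i\le j$. By \eqref{eqCrit}, the sequence
\[
A^{-i}\exp\Big(\theta H(Z_i)+\delta\sum_{m=0}^{i-1}H(Z_m)\Big)
\]
is a supermartingale, so that $\PP_z(\Omega)\le A^je^{\theta H(z)-j\delta R}$. By the Markov property at time $j$, the measure $\PP_z(Z_{j+1}\in\cdot\,,\,\Omega)$ is dominated by $\PP_z(\Omega)e^{aH}\mu$. Altogether,
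\[
K_{j+1}(z,z')\le je^{aR}+A^je^{\theta H(z)+aH(z')-j\delta R}.
\]
By continuity this holds for every $z'$ and every $R$. Choose $j\delta R=\theta H(z)+aH(z')$.
\end{proof}

We now verify the two conditions in \eqref{eqCrit}.

\subsection{The Lyapunov condition.}

For networks, estimates of the following kind are due to Rey-Bellet and Thomas \cite{RBT}, Carmona \cite{Carmona} and Cuneo, Eckmann, Hairer and Rey-Bellet \cite{CEHR}.

\begin{lem}\label{LemLyap}
For every $0<\theta<1/T_{\max}$ there exist $A>0$ and $\delta\in(0,\theta)$ such that $P_1e^{\theta H}\le Ae^{(\theta-\delta)H}$. Moreover, for all $t\ge0$,
\begin{equation}\label{eqMean}
P_tH\le Ce^{-ct}H+C .
\end{equation}
\end{lem}

\begin{proof}
Write $h=H(z)$ and $I=\int_0^1|Z_{t,B}|^2\dd t$. For small $\eps>0$ and $0\le t\le1$, let $\theta_t=\theta+\eps(1-t)$. Then
\begin{align*}
e^{-\theta_tH}(\partial_t+L)e^{\theta_tH}&=-\eps H+\theta_t\sum_b\big[z_bF_b-\gamma_b(1-\theta_tT_b)z_b^2+D_b\big]\\
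&\le C_\eps-c_1|z_B|^2,
\end{align*}
where $c_1>0$ does not depend on $\eps$. By It\^o's formula and Fatou's lemma,
\begin{equation}\label{eqExp}
\E_z\,e^{\theta H(Z_1)+c_1I}\le e^{C_\eps}e^{(\theta+\eps)h}.
\end{equation}

We claim that for some $\kappa,c_2>0$ and all large $h$,
\begin{equation}\label{eqDiss}
\PP_z(I\le\kappa h)\le Ce^{-c_2h}.
\end{equation}
Indeed,
\[
H(Z_t)=h+\int_0^t\sum_b\big(Z_{s,b}F_b(Z_s)-\gamma_bZ_{s,b}^2+D_b\big)\dd s+N_t,
\]
where $N$ is a continuous local martingale with $\langle N\rangle_1\le CI$. By the exponential martingale inequality, the events
\[
\Big\{I\le\kappa h,\ \sup_{t\le1}|N_t|\ge h/4\Big\}\qquad\text{and}\qquad\Big\{\sup_{t\le1}|W_t|^2\ge\kappa h\Big\}
\]
have probability at most $Ce^{-c_2h}$, with $c_2$ depending on $\kappa$. Suppose that $I\le\kappa h$ and that neither event occurs. As long as $H(Z_t)\in[h/2,2h]$, the drift term above is at most $C\kappa h+o(h)$ in absolute value. So for $\kappa$ small and $h$ large the energy stays in this interval up to time $1$. Then $Z$ satisfies \eqref{eqPath} with $E=h/2$ and
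\[
w_b(t)=\int_0^t\big(F_b(Z_s)-\gamma_bZ_{s,b}\big)\dd s+\sqrt{2D_b}\,W^b_t,\qquad\sup_t|w(t)|^2\le C\kappa h+o(h).
\]
For $\kappa$ small this contradicts Assumption \ref{Hyp2}, which proves \eqref{eqDiss}.

Fix $\theta'\in(\theta,1/T_{\max})$. On $\{I>\kappa h\}$ use \eqref{eqExp}. On its complement use H\"older's inequality, \eqref{eqExp} for $\theta'$, and \eqref{eqDiss}. For large $h$ this gives
\[
\E_ze^{\theta H(Z_1)}\le C'_\eps\,e^{(\theta+\eps)h}\big(e^{-c_1\kappa h}+e^{-c_2(1-\theta/\theta')h}\big).
\]
The first assertion follows by taking $\eps$ small, bounded values of $h$ being covered by \eqref{eqExp}. Jensen's inequality then gives $P_1H\le(1-\delta/\theta)H+C$. Since $P_tH\le e^{Ct}H$, we get \eqref{eqMean}.
\end{proof}

By \eqref{eqMean} and the Krylov--Bogoliubov argument, an invariant probability measure $\mu$ exists. As $P_1e^{\theta H}\le\frac12e^{\theta H}+C$, any such measure satisfies
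\begin{equation}\label{eqMom}
\int e^{\theta H}\dd\mu<\infty\qquad\text{for all }\theta<1/T_{\max}.
\end{equation}

\subsection{An upper bound on densities.}

Let $L^\dagger$ be the adjoint of $L$ with respect to Lebesgue measure. We need the usual hypoelliptic estimate, with constants that grow polynomially in the energy. Global estimates in the same spirit appear in \cite{EH}.

\begin{lem}\label{LemLoc}
There exist $C,m$ such that every smooth solution $u\ge0$ of $\partial_tu=L^\dagger u$ on $(0,\infty)\times\R^n$ satisfies, for all $z_0$,
\[
u(1,z_0)\le CH(z_0)^m\sup_{1/2\le t\le3/2}\int_{\{|H-H(z_0)|\le1\}}u(t,z)\dd z .
\]
\end{lem}

\begin{proof}
In this proof $M$ denotes quantities of the form $CH(z_0)^m$, with $C$ and $m$ independent of $z_0$ and $u$. Since $H\in\mathcal P$, we have $|H-H(z_0)|\le1$ on a ball of radius $r=1/M$ around $z_0$. Put $z=z_0+r\zeta$. On the cylinder $\mathcal Q=\{|t-1|<1/2,\ |\zeta|<1\}$ the equation reads $\mathcal Ku=0$, with
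\[
\mathcal K=Y_0+\sum_bY_b^2+\varphi .
\]
Here $Y_b=r^{-1}\sqrt{D_b}\,\partial_{\zeta_b}$ has constant coefficients, $-Y_0$ is the sum of $\partial_t$ and the rescaled drift, and $\varphi$ is a function. Each derivative of each coefficient is bounded by some $M$. Let $|\cdot|_s$ and $\langle\cdot,\cdot\rangle_s$ be the norm and scalar product of the Sobolev space of order $s$ on $\R^{n+1}$. Below, $f$ is smooth and supported in a fixed compact subset of $\mathcal Q$.

We use Kohn's bracket estimate (\cite{Kohn}, \cite[Section 22.2]{Hormander}). If $Y$ is one of the fields $Y_0,Y_b$ or an iterated bracket of them, then
\[
|Yf|_{\eps-1}\le C\big(|\mathcal Kf|_0+|f|_0\big),
\]
where $\eps>0$ depends only on the length of the bracket. This estimate requires no rank condition, and its constant depends on $\mathcal K$ only through a bound on finitely many derivatives of the coefficients. Apply it to $M^{-2}\mathcal K$, that is, to the fields $M^{-2}Y_0$ and $M^{-1}Y_b$, with $M$ so large that those derivatives are bounded by $1$. Each bracket is just divided by a power of $M$. Hence the estimate holds for $\mathcal K$ with a constant of type $M$.

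By Assumption \ref{Hyp1}, $\partial_t$ and the $\partial_{\zeta_i}$ are combinations of a fixed finite family of such fields $Y$, and each derivative of the coefficients is bounded by some $M$. We obtain, for some $\eps>0$ and for $s=0$,
\begin{equation}\label{eqSub}
|f|_{s+\eps}\le M\big(|\mathcal Kf|_s+|f|_s\big).
\end{equation}
Cut off the coefficients of $Y_0$ and $\varphi$ away from the support of $f$, and let $\Lambda=(1-\Delta_{t,\zeta})^{1/2}$. The $Y_b$ commute with $\Lambda^s$, so $[\mathcal K,\Lambda^s]$ has order $s$ and norm at most $M$. Thus \eqref{eqSub} extends to every real $s$: apply the case $s=0$ to $\chi\Lambda^sf$, where the cutoff $\chi$ equals $1$ near the support of $f$, and recall that $f\mapsto(1-\chi)\Lambda^sf$ is smoothing. The same commutator bound and an integration by parts give
\begin{equation}\label{eqEner}
\sum_b|Y_bf|_s^2\le-\langle\mathcal Kf,f\rangle_s+M|f|_s^2 .
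\end{equation}

Now let $\chi,\chi'\in C_c^\infty(\mathcal Q)$, with $\chi'=1$ near the support of $\chi$. Then
\[
\mathcal K(\chi u)=2\sum_bY_b\big((Y_b\chi)u\big)+\Big(Y_0\chi-\sum_bY_b^2\chi\Big)u .
\]
Inserting this in \eqref{eqEner} and integrating by parts yields $|Y_b(\chi u)|_s\le M|\chi'u|_s$. This bound, with $\partial_{\zeta_b}\chi$ in place of $\chi$, shows that $|\mathcal K(\chi u)|_s\le M|\chi'u|_s$. By \eqref{eqSub},
\[
|\chi u|_{s+\eps}\le M|\chi'u|_s .
\]
Finitely many such steps lead from $s=-n-1$ to $s\ge n+1$. The Sobolev embedding and its dual give $u(1,z_0)\le M\|u\|_{\mathbb L^1(\mathcal Q)}$, and the lemma follows.
\end{proof}

Apply the lemma to $u=\rho_t(z,\cdot)$, and then to $u=\rho$ together with \eqref{eqMom}. For every $\theta<1/T_{\max}$ we find
\begin{equation}\label{eqUp}
\rho_1(z,z')\le CH(z')^m,\qquad\rho\le C_\theta H^me^{-\theta H}.
\end{equation}

\subsection{A lower bound on the steady state.}

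Let $\rho$ be the density of an invariant probability measure. Put $\beta=1/T_{\min}$ and write $\rho=e^{-\beta H}g$. Conjugations of this kind are familiar from the study of entropy production \cite{LS,RBT2}. A direct computation turns $L^\dagger\rho=0$ into $\tilde Lg+Gg=0$, where
\begin{align*}
\tilde L&=-X+\sum_b\big[(-F_b-\tilde\gamma_bz_b)\partial_b+D_b\partial_b^2\big],\qquad\tilde\gamma_b=\gamma_b(2\beta T_b-1),\\
G&=\sum_b\big[\gamma_b(\beta T_b-1)(\beta z_b^2-1)+\beta z_bF_b-\partial_bF_b\big].
\end{align*}
The choice of $\beta$ has two effects. First, $\tilde\gamma_b>0$. So $\tilde L$ generates a process $\tilde Z$ of the form \eqref{eqSDE}, with data $(-X,-F)$, frictions $\tilde\gamma_b$ and temperatures $D_b/\tilde\gamma_b$. Second, the coefficient of $z_b^2$ in $G$ is non-negative, so that for every $\eps>0$
\begin{equation}\label{eqG}
G\ge-\eps H-C_\eps .
\end{equation}
The process $g(\tilde Z_t)\exp\int_0^tG(\tilde Z_s)\dd s$ is a non-negative local martingale. Hence
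\begin{equation}\label{eqFK}
g(z)\ge\E_z\Big[g(\tilde Z_t)\exp\int_0^tG(\tilde Z_s)\dd s\Big].
\end{equation}

The proof of the next lemma adapts an argument of Hairer \cite{Hairer}.

\begin{lem}\label{LemPos}
Under Assumption \ref{Hyp1} alone, $\rho>0$ everywhere. In particular there is at most one invariant probability measure.
\end{lem}

\begin{proof}
Suppose that $S=\{g=0\}$ is not empty. By \eqref{eqFK}, $\PP_z(\tilde Z_1\in S)=1$ for $z\in S$. Let $P^0_t$ be the semigroup generated by $-X+\sum_bD_b(\partial_b^2-z_b\partial_b)$. This process and $\tilde Z$ do not explode, and their drifts differ only in the directions of the noise. By Girsanov's theorem their laws on $[0,1]$ are equivalent. Thus $P^0_1\mathbf 1_S=1$ on $S$, and so $P_1^0\mathbf 1_S\ge\mathbf 1_S$.

For $P^0_t$ all temperatures equal $1$, so the finite measure $e^{-H}\dd z$ is invariant. Therefore $P_1^0\mathbf 1_S=\mathbf 1_S$ almost everywhere. The function $P_1^0\mathbf 1_S$ is continuous, so it takes only the values $0$ and $1$, and it is identically $1$ by connectedness. Then $\rho=0$ almost everywhere, which is absurd.

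Uniqueness follows because distinct ergodic invariant measures are mutually singular.
\end{proof}

\begin{lem}\label{LemLow}
Under Assumptions \ref{Hyp1} and \ref{Hyp2}, for every $\beta'>1/T_{\min}$ there exists $c>0$ such that $\rho\ge ce^{-\beta'H}$.
\end{lem}

\begin{proof}
Lemma \ref{LemLyap} applies to $\tilde Z$. Let $h=H(z)$ and $t=C_1(1+\ln h)$, with $C_1$ large. By \eqref{eqMean} there is a constant $C_2$, independent of $z$, such that
\[
\E_zH(\tilde Z_t)\le C_2,\qquad\E_z\int_0^tH(\tilde Z_s)\dd s\le C_2h .
\]
With probability at least $1/2$ we thus have both $H(\tilde Z_t)\le4C_2$ and $\int_0^tH(\tilde Z_s)\dd s\le4C_2h$. By \eqref{eqG} and \eqref{eqFK},
\[
g(z)\ge\frac12\Big(\min_{\{H\le4C_2\}}g\Big)\exp\big(-4C_2\eps h-C_\eps C_1(1+\ln h)\big).
\]
The minimum is positive by Lemma \ref{LemPos}, and $\eps$ is arbitrary.
\end{proof}

\subsection{Conclusion.}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
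Existence, uniqueness and positivity have been proved, and \eqref{eqTails} follows from \eqref{eqUp} and Lemma \ref{LemLow}. The same two bounds give $K_1(z,z')\le e^{aH(z')}$ for some $a$, because $H\ge1$. Lemma \ref{LemCrit} therefore applies. Taking $j$ large and using \eqref{eqMom}, we find a time $t_1$ such that
\begin{equation}\label{eqK}
K_{t_1}\in\mathbb L^4(\mu\otimes\mu),\qquad\|K_{t_1}(z,\cdot)\|_2+\|K_{t_1}(\cdot,z)\|_2\le e^{CH(z)} .
\end{equation}
In particular $P_{t_1}$ is compact on $\mathbb L^2(\mu)$ and bounded from $\mathbb L^2(\mu)$ to $\mathbb L^4(\mu)$.

\smallskip

\emph{Spectral gap.} Let $\mathbb L^2_0$ be the space of centred functions. Suppose that $P_{t_1}$ has an eigenvalue of modulus one on $\mathbb L_0^2$. The eigenspace is finite dimensional and stable under the semigroup. So there exist $0\ne f\in\mathbb L^2_0$ and $\omega\in\R$ with $P_tf=e^{i\omega t}f$ for all $t$. Then $Lf=i\omega f$ in distributions, and $f$ is smooth.

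We have $|f|^2\le P_t|f|^2$, and both sides have the same integral, so they are equal. Hence
\[
0=L|f|^2=2\sum_bD_b|\partial_bf|^2 .
\]
Thus $\partial_bf=0$ and $Xf=i\omega f$. If $Yf=0$, it follows that $[X,Y]f=[\partial_b,Y]f=0$. So all the fields \eqref{eqBrackets} annihilate $f$, and $f$ is constant, a contradiction.

The spectral radius of $P_{t_1}$ on $\mathbb L^2_0$ is therefore less than one. Consequently there is a time $t_0$ such that
\begin{equation}\label{eqHalf}
\|P_{t_0}g\|_4\le\tfrac12\|g\|_2\qquad\text{for all }g\in\mathbb L^2_0 .
\end{equation}
Set $\lambda=t_0^{-1}\ln\frac32$. The variance estimate follows from \eqref{eqHalf} and duality.

\smallskip

\emph{Hypercontractivity.} We use a classical argument of Glimm \cite{Glimm}. Let $f=m+g$ be real, with $m$ constant and $g$ centred, and put $v=P_{t_0}g$. Since $v$ is centred and $4mv^3\le2m^2v^2+2v^4$,
\[
\|P_{t_0}f\|_4^4\le m^4+8m^2\|v\|_4^2+3\|v\|_4^4\le\big(m^2+\|g\|_2^2\big)^2=\|f\|_2^4 .
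\]
Interpolate with the contraction property on $\mathbb L^\infty$ and on $\mathbb L^1$. Then $P_{t_0}$ is a contraction from $\mathbb L^p$ to $\mathbb L^q$, with $q=2p$ if $p\ge2$, and with $1-\frac1q=\frac32(1-\frac1p)$ if $p\le2$. In both cases $q-1\ge\frac32(p-1)$. Iterating gives (1) for $P_t$, and duality gives it for $P_t^*$.

\smallskip

\emph{Entropy.} For a bounded probability density $f$, the derivative of $\ln\|f\|_p$ at $p=1$ is $\Ent_\mu(f)$. Differentiating $\|Q_{t_0}f\|_{1+3s/2}\le\|f\|_{1+s}$ at $s=0$ gives $\Ent_\mu(Q_{t_0}f)\le\frac23\Ent_\mu(f)$. This extends to all densities by truncation and lower semicontinuity. As the entropy is non-increasing in time, (2) follows.

\smallskip

\emph{Pointwise bound.} For $t\ge0$ let $p=1+(2/3)^{\lfloor t/t_0\rfloor/2}$, with conjugate exponent $p'$. We have just seen that $P_t$ is a contraction from $\mathbb L^p$ to $\mathbb L^{p'}$. So for almost every $z'$,
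\[
K_{t+2t_1}(z,z')=\int K_{t_1}(z,\cdot)\,P_t\big[K_{t_1}(\cdot,z')\big]\dd\mu\le\|K_{t_1}(z,\cdot)\|_p\,\|K_{t_1}(\cdot,z')\|_p .
\]
Both functions on the right have integral one. Interpolating between $\mathbb L^1$ and $\mathbb L^2$ and using \eqref{eqK}, we bound the product by $\exp\big(2C(p-1)(H(z)+H(z'))\big)$. By continuity, this proves (3) for $t\ge2t_1$. For $1\le t\le2t_1$ we use $K_t(z,z')\le e^{aH(z')}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorLSI}]
Fix $t$ with $\frac32e^{-\lambda t}\le\frac12$. The drift is Lipschitz and the noise is additive. By Gronwall's lemma, $Z_t$ is a Lipschitz function of the Brownian path for the uniform norm, with a constant independent of the starting point. The Gaussian log-Sobolev inequality \cite{Gross} then gives
\[
P_t(g^2\ln g^2)-P_t(g^2)\ln P_t(g^2)\le C_t\,P_t|\na g|^2 .
\]
Integrating with respect to $\mu$ we get
\[
\Ent_\mu(g^2)\le C_t\int|\na g|^2\dd\mu+\Ent_\mu\big(P_t(g^2)\big),
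\]
and the last term is at most $\frac12\Ent_\mu(g^2)$.
\end{proof}

\section{Networks of oscillators with $k\le l$.}\label{SecNet}

In this section $H$ and $X$ are given by \eqref{eqHam}. We check Assumption \ref{Hyp2} in two steps. A virial identity shows that a fixed fraction of the energy is kinetic. A scaling argument, as in \cite{RBT,Carmona,CEHR}, then shows that this kinetic energy is seen by the baths.

\begin{lem}\label{LemVir}
Suppose that $U\ge1$, and that a smooth vector field $\xi(x)$ satisfies
\[
|\na\xi|\le C,\qquad|\xi|^2\le CU,\qquad\xi\cdot\na U\ge cU-C .
\]
Then there exists $c'>0$ such that, for $E$ large, every path \eqref{eqPath} satisfies
\[
\int_0^1|y(t)|\dd t+\sup_t|w(t)|\ge c'\sqrt E .
\]
\end{lem}

\begin{proof}
We have $\dot x=y$, and $y-w$ has derivative $-\na U(x)$. Let $\chi(t)=t(1-t)$. Since $|y|+|\xi(x)|\le C\sqrt E$, an integration by parts gives
\begin{align*}
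\int_0^1\chi\,\xi\cdot\na U\dd t&=\int_0^1(y-w)\cdot\big(\chi'\xi+\chi\,(y\cdot\na)\xi\big)\dd t\\
&\le C\sqrt E\Big(\int_0^1|y|\dd t+\sup|w|\Big).
\end{align*}
As $U\ge E-\frac12|y|^2$, the left-hand side is at least $cE/6-C\sqrt E\int_0^1|y|\dd t-C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorLang}]
Outside a compact set $|\na\sqrt U|\ge c$. Following the gradient flow of $\sqrt U$ down to that set shows that $|x|\le C\sqrt{U(x)}$. Since $[\partial_{y_i},X]=\partial_{x_i}$, Assumption \ref{Hyp1} holds. Choose a smooth $\xi$ equal to $U\na U/|\na U|^2$ outside a compact set. There
\[
\xi\cdot\na U=U,\qquad|\xi|^2\le CU,\qquad|\na\xi|\le C+C\frac{U|\na^2U|}{|\na U|^2}\le C .
\]
As $z_B=y$, Lemma \ref{LemVir} gives Assumption \ref{Hyp2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmNet}]
Let $\Phi(x)=|x|^k+\sum_e|x_e|^l$. The graph is connected, some $a_i$ is positive, and $k\le l$. Therefore
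\[
\Phi\le C\Big(1+\sum_ia_i|x_i|^k+\sum_e|x_e|^l\Big).
\]
The hypotheses give $U_i(r)\ge a_i|r|^k/k-C\ln(2+|r|)$, and both $V_e(r)$ and $rV_e'(r)$ are at least $c|r|^l-C$. It follows that
\begin{equation}\label{eqCoer}
c\Phi-C\le U\le C\Phi+C,\qquad x\cdot\na U\ge c\Phi-C .
\end{equation}
We fix the additive constant so that $U\ge1$. The growth conditions of Assumption \ref{Hyp1} are then satisfied, and Lemma \ref{LemVir} applies with $\xi(x)=x$.

\smallskip

\emph{Brackets.} We show that $\partial_{y_i}\in\mathcal M$ for every marked vertex $i$. This implies $\partial_{x_i}=[\partial_{y_i},X]\in\mathcal M$. The claim holds for $i\in B$. Let $i$ be marked, let $j$ be its only unmarked neighbour, and let $e$ be the edge between them. In
\[
[\partial_{x_i},X]=-\sum_{i'}\partial_{x_i}\partial_{x_{i'}}U\;\partial_{y_{i'}}
\]
all the terms with $i'\ne j$ belong to $\mathcal M$. Hence $V_e''(x_e)\partial_{y_j}\in\mathcal M$. Further brackets with $\partial_{x_i}$ give $V_e^{(\nu)}(x_e)\partial_{y_j}\in\mathcal M$ for all $\nu\ge2$. By hypothesis (2) and compactness, $\Sigma=\sum_{\nu=2}^mV_e^{(\nu)}(x_e)^2$ is bounded away from zero for some $m$. Thus $1/\Sigma\in\mathcal P$ and $\partial_{y_j}\in\mathcal M$.

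\smallskip

\emph{Observability.} Suppose that Assumption \ref{Hyp2} fails. Then along a sequence $E\to\infty$ there are paths \eqref{eqPath} with
\[
\int_0^1|y_B|^2\dd t+\sup|w|^2=o(E).
\]
By Lemma \ref{LemVir}, $\int_0^1|y|\dd t\ge c\sqrt E$. Divide $[0,1]$ into intervals of length $\tau=1/\lceil E^{1/2-1/l}\rceil$. Since $|y|\le C\sqrt E$, the mean of $|y|$ is at least $c\sqrt E/2$ on a fixed proportion of these intervals. On one of those, say $[t_*,t_*+\tau]$, the mean of $|y_B|^2$ is $o(E)$.

For $0\le s\le1$, evaluate the path at time $t_*+\tau s$ and set
\[
v_i(s)=\frac{y_i}{\sqrt E},\qquad r_e(s)=\frac{x_e}{\tau\sqrt E},\qquad u_i(s)=\frac{\tau U_i'(x_i)}{\sqrt E}.
\]
Put also $\phi_e(r)=\tau E^{-1/2}V_e'(\tau\sqrt E\,r)$. Then $\dot r_e=v_i-v_j$ for $e=(i,j)$, and uniformly in $s$,
\begin{equation}\label{eqLim}
v_i(s)=v_i(0)-\int_0^s\Big(u_i+\sum_{e\ni i}\pm\phi_e(r_e)\Big)\dd s'+o(1),
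\end{equation}
where the signs are given by the orientation.

By \eqref{eqCoer}, $|x|\le CE^{1/k}$ and $|x_e|\le CE^{1/l}$. So $v_i$ and $r_e$ are bounded. Because $k\le l$, we also have $\tau E^{1/2-1/k}\le1$, which gives
\[
|u_i|\le C,\qquad|\dot u_i|\le C|v_i| .
\]
Finally $\phi_e(0)\to0$ and $\phi_e'(r)=\tau^2V_e''(\tau\sqrt E\,r)$, where $\tau^2(\tau\sqrt E)^{l-2}$ stays between two positive constants. So the $\phi_e$ are locally Lipschitz, uniformly in $E$, and by hypothesis (2) all their limits are strictly increasing.

By the Arzel\`a--Ascoli theorem, all these functions converge locally uniformly along a subsequence. We keep the same names for the limits. They satisfy \eqref{eqLim} without error term, $v_b\equiv0$ for $b\in B$, and $\int_0^1|v|\dd s>0$.

Suppose that $v\equiv0$ at a vertex $i$ and at all its neighbours except possibly $j$, and let $e$ join $i$ and $j$. Then $u_i$ is constant, and so is $r_{e'}$ for every other edge $e'$ at $i$. By \eqref{eqLim}, $\phi_e(r_e)$ is constant. Hence $r_e$ is constant and $v_j\equiv0$. Since $B$ controls the graph, $v\equiv0$, a contradiction.
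\end{proof}

\begin{ex}
The Fermi--Pasta--Ulam--Tsingou chain with fixed ends has
\[
U=\sum_{i=0}^NV(x_{i+1}-x_i),\qquad x_0=x_{N+1}=0,\qquad V(r)=\tfrac12r^2+\alpha_3r^3+\alpha_4r^4,
\]
with $\alpha_3\in\R$ and $\alpha_4>0$. Regard the two extreme terms as pinning potentials. Then Theorem \ref{ThmNet} applies with $k=l=4$ and $B=\{1,N\}$. The chain is thus hypercontractive for every $N$, $T_1$ and $T_N$, whether or not $V$ is convex.
\end{ex}

\begin{ex}
When $k=l=2$ and $F=0$, the drift is Lipschitz and Corollary \ref{CorLSI} applies. The steady state satisfies a log-Sobolev inequality, and hence a Poincar\'e inequality. The pinning may have several wells, and the potentials need not be close to quadratic ones, even at infinity.
\end{ex}

\section{Networks of oscillators with $k>l$.}\label{SecNo}

We work under the hypotheses of Theorem \ref{ThmNo}. Assumption \ref{Hyp1} still holds, since $H$ is a polynomial with $H\ge c|z|^2$ and the bracket computation above did not use $k\le l$.

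The obstruction comes from breathers: a single oscillator with high energy moves too fast to exchange energy with its neighbours. Hairer and Mattingly \cite{HM} analysed this mechanism for harmonic coupling, and showed that it can destroy the spectral gap. To rule out \eqref{eqEnt} out of equilibrium, we must also know that the steady state does not give breathers too small a mass. We begin with this point. Let $\mathcal B(z)$ be the unit ball centred at $z$.

\begin{lem}\label{LemTemp}
If $\mu$ is an invariant probability measure, then $\mu(\mathcal B(z))\ge\exp(-CH(z)^m)$ for some $C,m$ and all $z$.
\end{lem}

\begin{proof}
By Lemma \ref{LemPos}, $\psi=\ln\rho$ is smooth. It solves
\begin{equation}\label{eqPsi}
X\psi=\sum_b\big[D_b\big(\partial_b^2\psi+(\partial_b\psi)^2\big)+\gamma_bz_b\partial_b\psi+\gamma_b\big].
\end{equation}
Multiply by $\chi(H/E)^2$, where $\chi$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and integrate with respect to Lebesgue measure. The left-hand side gives zero. An integration by parts and the Cauchy--Schwarz inequality yield
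\[
\sum_b\int_{\{H\le E\}}(\partial_b\psi)^2\dd z\le CE\operatorname{vol}\{H\le2E\}.
\]
So $\partial_b\psi$ and $(\partial_b\psi)^2$ are tempered distributions. By \eqref{eqPsi}, so is $X\psi$.

The vector fields $Y$ with coefficients in $\mathcal P$ for which $Y\psi$ is tempered form a Lie algebra and a $\mathcal P$-module. By Assumption \ref{Hyp1}, $\na\psi$ is therefore tempered. Let $\varphi$ be a smooth probability density supported in $\mathcal B(0)$. Then $\na\psi*\varphi$, and hence $\psi*\varphi$, has polynomial growth. By Jensen's inequality,
\[
e^{\psi*\varphi(z)}\le\rho*\varphi(z)\le C\mu(\mathcal B(z)).\qedhere
\]
\end{proof}

Fix a vertex $0\notin B$. Let $z_E$ be the point with $y_0=\sqrt{2E}$ and all other coordinates zero.

\begin{lem}\label{LemBreath}
Let $t_E=E^{1/(4k)}$. As $E\to\infty$, $\PP_z(H(Z_{t_E})\ge E/2)\to1$ uniformly in $z\in\mathcal B(z_E)$.
\end{lem}

\begin{proof}
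Put $\delta=E^{-1/k}$, $x=E^{1/k}\tilde x$ and $y=E^{1/2}\tilde y$. Let $\zeta=(\tilde x_i,\tilde y_i)_{i\ne0}$, and let $c_i>0$ be the leading coefficient of $U_i$. Since $l<k$,
\[
\tilde H:=H/E=h_0+h_1+\delta R(\tilde x,\delta),
\]
where $R$ is a polynomial and
\[
h_0=\tfrac12\tilde y_0^2+c_0\tilde x_0^k,\qquad h_1=\sum_{i\ne0}\big(\tfrac12\tilde y_i^2+c_i\tilde x_i^k\big).
\]
With the Poisson bracket $\{f,g\}=\na_{\tilde y}f\cdot\na_{\tilde x}g-\na_{\tilde x}f\cdot\na_{\tilde y}g$, we have $X=\delta^{1-k/2}\{\tilde H,\cdot\}$.

\smallskip

\emph{An approximate first integral.} On the annulus $\{1/2<h_0<2\}$ there is an angle variable $\vartheta$ such that $\{h_0,\cdot\}=\omega(h_0)\partial_\vartheta$, with $\omega$ smooth and positive. Let $\mathcal R$ be the Poisson algebra of formal power series in $\zeta$ whose coefficients are smooth functions on the annulus. Let $\mathcal R_0$ consist of the elements with zero average in $\vartheta$.

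The operator $\{h_0,\cdot\}$ is invertible on $\mathcal R_0$. For $i\ne0$, give $\tilde x_i$ weight $1$ and $\tilde y_i$ weight $k/2$. Then $\{h_1,\cdot\}$ preserves $\mathcal R_0$ and raises weights by $k/2-1\ge1$. A Neumann series shows that $\{h_0+h_1,\cdot\}$ is invertible on $\mathcal R_0$.

We can thus carry out the usual normal form construction in $\mathcal R[[\delta]]$. Suppose that the terms of order less than $j$ in $\delta$ have been made independent of $\vartheta$. Let $R_j$ be the coefficient of $\delta^j$, and $\bar R_j$ its average. Solve $\{S_j,h_0+h_1\}=\bar R_j-R_j$ and apply $\exp(\delta^j\{S_j,\cdot\})$, which replaces $R_j$ by $\bar R_j$. The product of all these maps is a Poisson automorphism $\Psi$, equal to the identity modulo $\delta$, and $\Psi\tilde H$ is independent of $\vartheta$. Hence $\{\tilde H,\Psi^{-1}h_0\}=0$.

Let $J$ be the truncation of $\Psi^{-1}h_0$ at total degree $k^2$ in $(\zeta,\delta)$. Then $J=h_0+\delta J_1$, where $J_1$ is a polynomial in $(\zeta,\delta)$ with smooth coefficients. The bracket $\{\tilde H,J\}$ is also such a polynomial, and it has no term of degree less than $k^2$.

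\smallskip

\emph{The exit time.} Consider the compact set
\[
\Omega=\{h_1+(h_0-1)^2\le\delta^{1/2}\}.
\]
On $\Omega$ we have $|\zeta|+\delta\le C\delta^{1/(2k)}$, so that
\[
|XJ|\le C\delta^{1-k/2}\delta^{k/2}=C\delta .
\]
In the new variables
\[
L-X=\sum_b\big(-\gamma_b\tilde y_b\partial_{\tilde y_b}+E^{-1}D_b\partial_{\tilde y_b}^2\big).
\]
This operator annihilates functions of $h_0$, because $0\notin B$. Hence $|LJ|+|L(J-1)^2|\le C\delta$ on $\Omega$. Also $L\tilde H\le C/E\le C\delta$. The function $\mathcal W=\tilde H-J+(J-1)^2$ therefore satisfies, on $\Omega$,
\[
\mathcal W=h_1+(h_0-1)^2+O(\delta),\qquad L\mathcal W\le C\delta .
\]
On $\mathcal B(z_E)$ we have $h_1+(h_0-1)^2\le C/E$. By Dynkin's formula, the probability of leaving $\Omega$ before time $t$ is at most $C(1+t)\delta^{1/2}$. It tends to zero for $t=t_E=\delta^{-1/4}$. Finally $H\ge E/2$ on $\Omega$ when $E$ is large.
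\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmNo}]
Suppose that $\mu$ is invariant and satisfies \eqref{eqEnt}. Let $f_E=\mathbf 1_{\mathcal B(z_E)}/\mu(\mathcal B(z_E))$. By Lemma \ref{LemTemp}, $\Ent_\mu(f_E)\le CE^m$. Hence
\[
\Ent_\mu(P^*_{t_E}f_E)\le CE^me^{-\lambda t_E}\longrightarrow0 .
\]
By Pinsker's inequality, $(P_{t_E}^*f_E)\mu$ converges to $\mu$ in total variation. But its mass on $\{H\ge E/2\}$ tends to $1$ by Lemma \ref{LemBreath}, whereas $\mu(H\ge E/2)\to0$.
\end{proof}

\section{Some further remarks.}\label{SecRem}

\subsection{Baths with an auxiliary variable.}

In the model of \cite{EPR}, in the form used in \cite{RBT}, the noise and the friction act on additional variables $r_b$. With coupling constants $\lambda_b\ne0$, the energy and the conservative field are
\[
H+\frac12\sum_br_b^2,\qquad X+\sum_b\lambda_b\big(r_b\partial_{y_b}-y_b\partial_{r_b}\big).
\]
This is again of the form \eqref{eqSDE}. For a network as in Theorem \ref{ThmNet} with $k=l=2$, both assumptions hold, and so do Theorem \ref{ThmMain} and Corollary \ref{CorLSI}.

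Indeed, the bracket of $\partial_{r_b}$ with the conservative field is $\lambda_b\partial_{y_b}$, which gives Assumption \ref{Hyp1} as before. Suppose next that $\int_0^1|r|^2\dd t+\sup|w|^2=o(E)$ along a sequence of paths. The functions $(r_b-w_b)/\sqrt E$ and $y_b/\sqrt E$ are uniformly Lipschitz. Hence, successively, $r_b$, $\int_0^ty_b\dd s$ and $y_b$ are uniformly $o(\sqrt E)$. The network alone then follows a path with a perturbation of size $o(\sqrt E)$ and energy in $[E/2,4E]$. The proof of Theorem \ref{ThmNet}, in which the ratio of the two energy bounds plays no role, excludes this.

\subsection{What is not proved.}

The rate $\lambda$ is not explicit, since compactness is used for the spectral gap and for Assumption \ref{Hyp2}. In particular, unlike the perturbative result of \cite{Menegaki}, Theorem \ref{ThmMain} says nothing about the dependence on the length of the chain.

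Also, Corollary \ref{CorLSI} requires Lipschitz forces. For a non-reversible semigroup, hypercontractivity at large times does not by itself give a log-Sobolev inequality. We do not know whether the steady state of the quartic chain satisfies one when the temperatures differ. Theorem \ref{ThmMain} shows that entropic convergence does not depend on the answer.

\end{document}
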